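\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\KK}{\mathbb K}
\newcommand{\LL}{\mathbb L}
\newcommand{\TT}{\mathbb T}
\newcommand{\D}{\Delta}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\ord}{\operatorname{ord}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\title[Punctured lines and affine lines]{Punctured lines and affine lines
on varieties not of log general type}
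\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend logarithmic bend-and-break to covering families of curves of log
canonical degree zero. The complement of an snc divisor $\D$ in a complex
projective manifold $X$ is covered by images of $\Gm$ if and only if
$K_X+(1-\epsilon)\D$ is pseudo-effective for no $\epsilon>0$. Hence every affine
variety which is not of log general type is covered by images of $\Gm$, which is
one direction of the Lang--Vojta conjecture for affine varieties. We then prove
the affine counterpart of the conjecture on rational curves in Calabi--Yau
manifolds: a smooth affine variety of log Kodaira dimension zero contains a
divisor covered by affine lines, unless it is a finite \'etale quotient of a
torus.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a complex projective manifold, $\D$ an snc divisor, and
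$V=X\setminus\D$. A limit of curves in $V$ may grow bubbles inside $\D$, and the
component which remains in $V$ then acquires new punctures. This is the
obstruction to logarithmic bend-and-break studied by McQuillan and Pacienza
\cite{MP}, who remove it by supposing that no stratum of $\D$ contains an affine
line. Our starting point, Lemma \ref{lem:key}, is that no hypothesis on $\D$ is
needed for curves through a general point along which $T_X(-\log\D)$ is trivial.
A degeneration of such curves is the flow of a vector field, and the vector field
extends by Hartogs' theorem.

These curves have degree zero against $K_X+\D$. The case of negative degree,
conjectured by Keel and McKernan \cite{KM}, was recently settled by Chen and Tseng
\cite{CT1}, who adapted a jet construction of Guo and Xie. It shows that $V$ is
covered by images of $\A^1$ exactly when $K_X+\D$ is not pseudo-effective, and so
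it stops short of log Calabi--Yau varieties. In degree zero we obtain:

\begin{thm}\label{thm:A}
Let $X$ be a complex projective manifold and $\D$ a reduced snc divisor. Then
$X\setminus\D$ is covered by non-constant images of $\Gm$ if and only if
$K_X+(1-\epsilon)\D$ is pseudo-effective for no $\epsilon>0$. In particular this
holds whenever $X$ has a covering family of curves $C$, of any genus, with
\[
(K_X+\D)\cdot C\le 0\qquad\text{and}\qquad \D\cdot C>0 .
\]
\end{thm}

The proof is in \S\ref{S:bb}. The boundary of an affine variety is big, so for
affine varieties the criterion becomes a dichotomy. As usual, a singular variety is
of log general type if a resolution of it is.

\begin{cor}\label{cor:lang}
A complex affine variety $U$ of positive dimension, with arbitrary singularities,
is either of log general type or covered by images of $\Gm$, and not both.
Consequently:
\begin{enumerate}
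\item[(a)] If every morphism $\Gm\to U$ is constant, for instance if $U$ is Brody
hyperbolic, then every closed subvariety of $U$ is of log general type.
\item[(b)] If $U$ is defined over a number field and, outside a fixed proper closed
subset, has finitely many points in every ring of $S$-integers of every finite
extension, then $U$ is of log general type.
\end{enumerate}
\end{cor}

The conjectures of Lang and Vojta, cf.\ \cite[Conjecture 4.3.3]{MV}, predict that a
variety is of log general type if and only if the non-constant images of connected
algebraic groups in it are not Zariski dense. Corollary \ref{cor:lang} proves the
``if'' direction for all affine varieties. For projective varieties that direction
depends on the Calabi--Yau case, which is open, cf.\ \cite{HMZ}. The positivity
criteria of \cite{MP,LZ,Sv} impose hypotheses on all strata of the boundary, while
here there is a hypothesis on the interior only. Rational curves with two moving
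contacts with an anticanonical divisor occur in the $K$-correspondences of Voisin
and Dedieu, see \cite{De}, and curves with trivial log tangent bundle are counted by
Keel and Yu \cite{KY} on log Calabi--Yau varieties containing an open torus.

One also expects a projective manifold with trivial canonical class to contain a
rational curve, unless it is an \'etale quotient of an abelian variety. For open
varieties the corresponding curves are affine lines, as in the log K3 surfaces of
\cite{CZ}. They do not cover the variety, and there need be no curve of negative
degree from which to produce them. They can, however, be found as degenerations of
the curves of Theorem \ref{thm:A}. Writing $\bar\kappa$ for the log Kodaira
dimension, we prove in \S\ref{S:structure}:

\begin{thm}\label{thm:B}
Let $V$ be a smooth complex affine variety of dimension $n$, in which no closed
subvariety of codimension at most one is covered by images of $\A^1$. Then
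$\bar\kappa(V)\ge0$, and there is a finite \'etale Galois cover $\widetilde V\to V$
on which a torus of dimension $n-\bar\kappa(V)$ acts faithfully. If every morphism
$\A^1\to V$ is constant, the stabilisers are finite.

In particular, a smooth affine variety with $\bar\kappa=0$ either contains a divisor
covered by images of $\A^1$, or is the quotient of $\Gm^n$ by a finite group acting
freely.
\end{thm}

Such a quotient contains no affine line, so the two alternatives exclude each
other. It also follows that a smooth affine variety with non-zero Euler
characteristic is of log general type or contains an affine line. Affineness cannot
be dropped, see Example \ref{ex:affine}.

Besides the minimal model program, we use two results from recent preprints, stated
in \S\ref{SS:known}: the theorem of Chen and Tseng, and the existence of very free
curves in the smooth locus of a klt Fano variety \cite{Xu,CT2}. The latter supplies
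rational curves of log canonical degree zero with an uncontrolled number of
punctures. The work of \S\ref{S:looking} is to reduce that number to two, and that
of \S\ref{S:structure} is to reduce it to one. Characteristic zero is used
throughout, and we do not bound the degrees of the resulting curves.

\section{Preliminaries}

\subsection{Set-up}\label{SS:setup}

Varieties are irreducible and defined over $\C$. Throughout, $X$ is smooth and
projective of dimension $n\ge1$, $\D=\sum_i\D_i$ is a reduced snc divisor, and
\[
V=X\setminus\D,\qquad \cT=T_X(-\log\D).
\]
At a smooth point of $\D$, with local equation $x$, the \emph{Euler vector} is the
element $x\partial_x$ of the fibre of $\cT$. It is characterised by mapping to zero
in $T_X$ and pairing to $1$ with $dx/x$. For $f:\PP^1\to X$ we put
$D\cdot f=\deg f^*D$. A non-constant map from $\PP^1$ to a smooth variety is
\emph{free}, respectively \emph{very free}, if the pull-back of the tangent bundle
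is nef, respectively ample. A free curve has anticanonical degree at least $2$.

\begin{defn}\label{defn:covered}
Let $C$ be $\A^1$ or $\Gm$. A quasi-projective variety $U$ is \emph{covered by} $C$
if there are a variety $Q$ and a dominant morphism $Q\times C\to U$ which is
non-constant on the general $\{q\}\times C$. An \emph{affine line} in $U$ is a
non-constant morphism $\A^1\to U$.
\end{defn}

The non-constant morphisms $C\to U$ form countably many algebraic families, and the
same is true if we prescribe contacts with the boundary. So either one of these
families is dominant, or all the curves in question lie in a countable union of
proper closed subsets. The second case is excluded if the curves pass through every
point of a non-empty Euclidean open set.

\begin{defn}\label{defn:family}
Let $P\subset\PP^1$ be finite. A \emph{family with punctures $P$} is a morphism
$F:M\times\PP^1\to X$, with $M$ a smooth variety, such that every
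$f_m=F(m,\cdot)$ is non-constant and $F^{-1}\D\subset M\times P$. The last condition
implies that differentiation along $M$ defines a map
\[
d_MF:\mathrm{pr}_M^*T_M\longrightarrow F^*\cT .
\]
\begin{enumerate}
\item[(i)] The family is \emph{Fuchsian} if $d_MF$ is an isomorphism.
\item[(ii)] A \emph{cylinder} is a family $g:Q\times\PP^1\to X$ with punctures
$\{0,\infty\}$ whose logarithmic differential
\[
\mathrm{pr}_Q^*T_Q\oplus\cO\cdot t\partial_t\longrightarrow g^*\cT
\]
is an isomorphism. Here $t$ is the coordinate on $\Gm\subset\PP^1$. In particular
$Q\times\Gm\to V$ is \'etale.
\end{enumerate}
\end{defn}

Indeterminacies have codimension at least two, so a morphism $Q\times C\to V$ as in
\ref{defn:covered} extends to a family once $Q$ is shrunk.

\subsection{Curves and Fano varieties}\label{SS:known}

\begin{thm}[{\cite[Theorem 1.1]{CT1}}]\label{thm:CT}
Let $Y$ be a projective manifold, $\D_Y$ a reduced snc divisor, and
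$C\not\subset\D_Y$ an integral curve with $(K_Y+\D_Y)\cdot C<0$. Then a general point
of $C$ lies on an affine line in $Y\setminus\D_Y$.
\end{thm}

\begin{thm}[{\cite[Theorem 1.1, Corollary 1.2]{Xu}, \cite[Corollary 6.2]{CT2}}]
\label{thm:Xu}
The smooth locus of a klt Fano variety of positive dimension contains a very free
rational curve.
\end{thm}

\begin{rmk}\label{rmk:lift}
We transport such curves in two standard ways.

(i) Let $Y$ be a general fibre of a fibration $X'\to Z$ of normal projective
varieties. Then $X'$ is smooth along $Y_{\rm reg}$, and the normal bundle is trivial.
So a very free curve $f$ in $Y_{\rm reg}$ is free in $X'_{\rm reg}$, and
$h^0(f^*\Omega_{X'})=\dim Z$.

(ii) Let $Y\dashrightarrow Y'$ be a birational contraction of normal projective
varieties. Its inverse is an open immersion outside a closed set of codimension at
least two. A general deformation of a free curve in $Y'_{\rm reg}$ misses this set
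\cite[II.3.7]{K}, and so is a free curve in $Y_{\rm reg}$. Its degree against a
divisor on $Y$ is the degree of the original curve against the push-forward. By
semicontinuity $h^0(f^*\Omega)$ does not increase, so very free curves stay very
free.
\end{rmk}

\subsection{Degree and dimension counts}

\begin{lem}\label{lem:degree}
In the set-up of \S\ref{SS:setup}:
\begin{enumerate}
\item[(i)] The general member $f$ of a dominant family with punctures $P$ is free,
and $(K_X+\D)\cdot f\le|P|-2$.
\item[(ii)] $V$ is covered by $\A^1$ if and only if $K_X+\D$ is not
pseudo-effective.
\item[(iii)] If $K_X+\D$ is pseudo-effective, a dominant family with punctures
$\{0,\infty\}$ restricts to a cylinder over some locally closed $Q\subset M$.
\end{enumerate}
\end{lem}

\begin{proof}
By generic smoothness, sections of $f^*T_X$ span its general fibre, so $f$ is free.
For the same reason there is a smooth locally closed $Q\subset M$ of dimension $n-1$
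through a general point $m$, such that
\[
(T_mQ\otimes\cO_{\PP^1})\oplus T_{\PP^1}(-\log P)\longrightarrow f_m^*\cT
\]
is generically an isomorphism. Its determinant is a non-zero section of a line
bundle of degree $|P|-2-(K_X+\D)\cdot f_m$, which gives (i). In (iii) this degree is
at most zero, so the determinant vanishes nowhere on $\{m\}\times\PP^1$, and we
shrink $Q$.

One half of (ii) follows from (i). For the other, if $K_X+\D$ is not
pseudo-effective then it is negative on a covering family of curves \cite{BDPP}.
Applying \ref{thm:CT} to a very general member shows that the affine lines of $V$ do
not lie in a countable union of proper closed subsets.
\end{proof}

\begin{lem}\label{lem:fuchs}
Suppose that $K_X+\D$ is pseudo-effective, and let $f$ be a free curve with
$(K_X+\D)\cdot f=0$. Then there is a Fuchsian family $F$ with punctures
$P\ne\emptyset$, such that $F^*\D=M\times P$ as divisors and
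$h^0(f_m^*\Omega_X)\le h^0(f^*\Omega_X)$ for all $m\in M$.
\end{lem}

\begin{proof}
Put $r=\D\cdot f=-K_X\cdot f\ge2$. A general deformation $h$ of $f$ is free,
satisfies the required inequality, and meets $\D$ transversally at $r$ distinct
points of $\PP^1$. Ordering these points gives a smooth variety $\mathcal H$,
\'etale over $\operatorname{Mor}(\PP^1,X)$, and a morphism
$\pi:\mathcal H\to(\PP^1)^r$. The kernel of $d\pi$ at $h$ consists of the sections of
$h^*T_X$ which are tangent to $\D$ at the $r$ points, that is, of $H^0(h^*\cT)$.

Shrink $\mathcal H$ so that $d\pi$ has constant rank. Every connected component $M$
of a fibre of $\pi$ is then smooth, with
\begin{equation}\label{eq:tangent}
T_hM=H^0(\PP^1,h^*\cT),
\end{equation}
and carries a family $F$ with $F^*\D=M\times P$. By \ref{lem:degree}(ii), the affine
lines of $V$ lie in a countable union $Z$ of proper closed subsets of $X$. Choose
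$M$ so that the image of $F$ is not contained in $Z$. If $h^*\cT$ is trivial for some
$h\in M$, then by \eqref{eq:tangent} the family is Fuchsian near $h$ and we are done.

Suppose not. Since $h^*\cT$ has degree zero, it then has a positive summand for every
$h\in M$. Thus for every $s\in\PP^1$ it has a non-zero section vanishing at $s$.

Let $\beta:E\to\PP^1$ be a double cover by an elliptic curve. Let $Y$ be a projective
resolution of the closure of the image of
\[
M\times E\longrightarrow X\times E,\qquad (h,e)\longmapsto(h\beta(e),e),
\]
such that the preimage of $\D$ and the fibres over $\beta^{-1}P$ together have snc
support. Let $\D_Y$ be the sum of those components of the preimage of $\D$ which
dominate $E$. After shrinking $M$ we have a dominant morphism $M\times E\to Y$ over
$E$, under which the preimage of $\D_Y$ lies in $M\times\beta^{-1}P$. Take $h\in M$
very general, so that $h(\PP^1)\not\subset Z$, and let $\tilde h:E\to Y$ be the
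corresponding section. The map
\[
\tilde h^*T_Y(-\log\D_Y)\longrightarrow T_E\cong\cO_E
\]
is surjective. Indeed $Y\to E$ is smooth along a section, and where the section meets
$\D_Y$, the fibre and $\D_Y$ together have normal crossings.

Let $\mathcal G$ be the kernel. Differentiation along $M$ gives a map
$T_hM\to H^0(\mathcal G)$, whose image spans the general fibre of $\mathcal G$. For
general $e\in E$ the map $Y\to X\times E$ is an immersion at $\tilde h(e)$. So by
\eqref{eq:tangent} and our supposition, some non-zero section of $\mathcal G$
vanishes at $e$. Completing it to a generic basis of sections shows that
$\deg\mathcal G>0$, that is, $(K_Y+\D_Y)\cdot\tilde h(E)<0$.

By \ref{thm:CT}, a general point $\tilde h(e)$ lies on an affine line in
$Y\setminus\D_Y$. As $E$ is elliptic, this line is contained in the fibre over $e$,
which meets the preimage of $\D$ only in $\D_Y$. It therefore projects to an affine
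line in $V$ through $h\beta(e)$. Hence $h(\PP^1)\subset Z$, a contradiction.
\end{proof}

\section{Looking for punctured lines}\label{S:looking}

\subsection{An instructive case}

Let $\D\subset\PP^2$ be a smooth cubic. General lines, parametrised so as to meet $\D$
at three fixed points $p_1,p_2,p_3$ of $\PP^1$, form a Fuchsian family. Consider those
through a general point $w$, and let the parameter of $w$ tend to $p_1$. Up to
reparametrisation this means that $p_2$ and $p_3$ collide, so the limit is a tangent
to $\D$ through $w$. It has two punctures, and it is still transverse to $\D$ at
$p_1$.

We perform the same degeneration on an arbitrary Fuchsian family. Lines cannot break,
but curves of higher degree can, and we must show that this creates no new punctures.
What is available in general is a differential equation. Choose a coordinate $s$ on
$\PP^1$ for which the punctures $p_1,\dots,p_r$ are finite. Then
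$(d_MF)^{-1}(\partial_sF)\,ds$ is a logarithmic $1$-form on $(\PP^1,P)$ with values in
vector fields on $M$, so
\begin{equation}\label{eq:fuchs}
(d_MF)^{-1}\partial_sF=\sum_{j=1}^r\frac{\rho_j}{s-p_j},\qquad \rho_j\in H^0(M,T_M).
\end{equation}
This is a non-linear Fuchsian system, which explains the terminology.

\subsection{The key lemma}

\begin{defn}\label{defn:degeneration}
Let $W\subset V$ be a coordinate ball, and let $N$ be an open neighbourhood of
$N_0=W\times\{0\}\times\C$ in $W\times\C\times\C$, with coordinates $(w,\tau,t)$. A
\emph{degeneration} based at $t_0\in\C$ is a holomorphic map
$\Phi:N\setminus N_0\to X$ such that
\begin{enumerate}
\item[(a)] $\Phi(w,\tau,t_0)=w$;
\item[(b)] $\Phi^*\D$ is either zero or the reduced divisor $\{t=0\}$;
\item[(c)] the differential along $W$, $d_w\Phi:\mathrm{pr}_W^*T_W\to\Phi^*\cT$, is an
isomorphism.
\end{enumerate}
Its \emph{velocity} is $A=(d_w\Phi)^{-1}\partial_t\Phi$, a vector field on $W$
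depending on $(\tau,t)$.
\end{defn}

\begin{lem}\label{lem:key}
Suppose that the velocity of a degeneration $\Phi$ extends holomorphically to a
neighbourhood of some point $(w_0,0,t_0)$. Then $\Phi$ extends holomorphically to
$N$, and its restriction $\Phi_0:W\times\C\to X$ to $N_0$ satisfies
{\rm(a)}, {\rm(b)} and {\rm(c)}, with the same alternative in {\rm(b)}.
\end{lem}

\begin{proof}
Near $(w_0,0,t_0)$ the vector field $\partial_t-A$ is holomorphic and transverse to
$\{t=t_0\}$. So it has a unique holomorphic first integral $\psi$, with values in $W$,
which equals $w$ on $\{t=t_0\}$. The field preserves $\tau$, and for $\tau\ne0$ it
annihilates $\Phi$. By (a), $\Phi=\psi$ for $\tau\ne0$. Thus $\Phi$ extends to a
neighbourhood of $(w_0,0,t_0)$, with $d_w\Phi$ invertible.

By (b), $\partial_\tau\Phi$ is a section of $\Phi^*\cT$, also along $\{t=0\}$. So by
(c),
\[
B=(d_w\Phi)^{-1}\partial_\tau\Phi
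\]
is holomorphic on all of $N\setminus N_0$. Its Laurent coefficients in $\tau$ are
holomorphic on the connected manifold $N_0$. By the previous paragraph the negative
ones vanish near $(w_0,0,t_0)$, so they vanish identically. Hence $B$ is holomorphic
on $N$.

The vector field $\partial_\tau-B$ is transverse to $N_0$ and annihilates both $t$ and
$\Phi$. Near any point of $N_0$ there are therefore coordinates $(w',\tau,t)$, with
$w'=w$ on $N_0$, in which this field is $\partial_\tau$. In these coordinates $\Phi$
does not depend on $\tau$. So it extends, and $\Phi_0$ inherits (a), (b) and (c) from
any nearby slice $\tau\neq0$.
\end{proof}

\begin{prop}\label{prop:collide}
Suppose that $K_X+\D$ is pseudo-effective. Let $F$ be a Fuchsian family with
$F^*\D=M\times P$, let $p\in P$, and let $\D_i$ be the component of $\D$ containing
$F(M\times\{p\})$. Then there is a cylinder $g:Q\times\PP^1\to X$ such that, on
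$Q\times\A^1$,
\[
g^*\D=g^*\D_i=Q\times\{0\}.
\]
\end{prop}

\begin{proof}
We may suppose that $p=p_1=0$ in \eqref{eq:fuchs}. Choose $c>0$ with $c<|p_j|$ for all
$j\ne1$. The map
\[
M\times(\PP^1\setminus P)\longrightarrow V\times\PP^1,\qquad
(m,s)\longmapsto(F(m,s),s)
\]
is \'etale, hence a finite covering over a dense Zariski open set. Near a general
point of $V\times\{0\}$, the complement of this open set is contained in
$V\times\{0\}$. So there are a ball $W\subset V$, an integer $e\ge1$, and a
holomorphic map $m(w,\tau)$ to $M$, defined for $w\in W$ and $0<|\tau|<\delta$, such
that
\[
F(m(w,\tau),\tau^e)=w .
\]
Take $\delta$ with $2\delta^e<c$, and put
\[
\Phi(w,\tau,t)=F(m(w,\tau),\tau^et),\qquad N=\{|\tau|<\delta,\ |\tau^et|<c\}.
\]
Since $d_wm$ is invertible, this is a degeneration based at $1$, with
$\Phi^*\D=\{t=0\}$. By \eqref{eq:fuchs} its velocity is
\[
A=\sum_j\frac{\tau^e\,\rho_j(w,\tau)}{\tau^et-p_j},
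\]
where $\rho_j(w,\tau)\in T_wV$ is the image of $\rho_j$ under $d_MF$ at
$(m(w,\tau),\tau^e)$. The $\rho_j(w,\tau)$ are algebraic over $V\times\PP^1$ and
holomorphic for $\tau\ne0$, so they have at worst poles along $\tau=0$. Consequently,
in the expansion
\[
A=\sum_{k\ge0}a_k(w,\tau)(t-1)^k,\qquad |t-1|<1/2,
\]
the orders $\ord_\tau a_k$ along $\tau=0$ are bounded below.

We claim that they are all non-negative. Otherwise the maximum
\[
\lambda=\max_k\frac{-\ord_\tau a_k}{k+1}
\]
exists and is positive. Replacing $\tau$ by a root of it, we may suppose that
$\lambda$ is an integer. Then
\[
\Psi(w,\tau,z)=\Phi(w,\tau,1+\tau^\lambda z),\qquad |\tau^\lambda z|<1/2,
\]
is a degeneration based at $0$, with $\Psi^*\D=0$. Its velocity
$\sum_k\tau^{\lambda(k+1)}a_kz^k$ is holomorphic and does not vanish identically on
$\tau=0$. Lemma \ref{lem:key} gives a holomorphic map $\Psi_0:W\times\C\to V$ with
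$\Psi_0(w,0)=w$ and $\partial_z\Psi_0\not\equiv0$. Each $\Psi_0(w,\cdot)$ is a locally
uniform limit of rational curves of a fixed degree. It therefore has finite area in
$X$, and so is algebraic. Thus affine lines pass through every point of a non-empty
open subset of $W$, contrary to \ref{lem:degree}(ii). This proves the claim.

So \ref{lem:key} applies to $\Phi$ itself. For every $w\in W$ the limit
$h=\Phi_0(w,\cdot)$ is algebraic, for the same reason as before. It satisfies
$h(1)=w$ and $h^*\D=[0]$ on $\A^1$, and by continuity $h(0)\in\D_i$. By
\S\ref{SS:setup} there is a dominant family of curves with these contacts, and
\ref{lem:degree}(iii) cuts it down to a cylinder.
\end{proof}

\section{Log Bend-and-Break in degree zero}\label{S:bb}

It remains to find a curve with which to start. The construction of the Mori fibre
space in the next proof is a known use of the ACC theorems, cf.\ \cite{DHP,Go}.

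\begin{lem}\label{lem:start}
Suppose that $K_X+\D$ is pseudo-effective, but $K_X+(1-\epsilon)\D$ is
pseudo-effective for no $\epsilon>0$. Then there is a free curve $f$ with
$(K_X+\D)\cdot f=0$.
\end{lem}

\begin{proof}
For $k\ge2$, a minimal model program for $K_X+(1-1/k)\D$ yields a birational
contraction $X\dashrightarrow X_k$ and a Mori fibre space $X_k\to Z_k$ \cite{BCHM}.
Write $D_k$ for the push-forward of $\D$ and $Y_k$ for a general fibre. Then $X_k$ is
$\Q$-factorial, $(X_k,(1-1/k)D_k)$ is klt, and $K_{X_k}+D_k$ is pseudo-effective. As
the relative Picard number is one, $D_k$ is relatively ample and
\[
K_{X_k}+t_kD_k\equiv_{Z_k}0\qquad\text{for some }t_k\in(1-1/k,1].
\]
In particular $Y_k$ is a klt Fano variety.

In a fixed dimension, the log canonical thresholds of reduced $\Q$-Cartier divisors on
klt varieties satisfy the ascending chain condition \cite[Theorem 1.1]{HMX}. Hence
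$(X_k,D_k)$ is log canonical for large $k$. For such $k$ the pair
$(Y_k,t_kD_k|_{Y_k})$ is log canonical and numerically trivial, and $D_k|_{Y_k}$ is
reduced and non-zero. In bounded dimension, only finitely many elements of a set
satisfying the descending chain condition occur as coefficients of such pairs
\cite[Theorem 1.5]{HMX}. The set $\{t_k\}$ satisfies that condition, since
$t_k\le1$ and $t_k\to1$. Hence $t_k=1$ for large $k$. Now apply \ref{thm:Xu} to $Y_k$,
and transport the curve to $X$ by \ref{rmk:lift}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Suppose that $V$ is covered by $\Gm$. By \ref{lem:degree}(i), $X$ is covered by curves
$f$ with $K_X\cdot f\le-2$ and $(K_X+\D)\cdot f\le0$. As $\D\cdot f\ge0$, the divisor
$K_X+(1-\epsilon)\D$ is negative on them for every $\epsilon>0$.

For the converse we may suppose, by \ref{lem:degree}(ii), that $K_X+\D$ is
pseudo-effective. Then \ref{lem:start} gives a free curve of degree zero,
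\ref{lem:fuchs} a Fuchsian family, and \ref{prop:collide} a cylinder.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:lang}]
Embed $U$ as a closed subvariety of an affine space. Let $X$ be a resolution of its
projective closure on which the pull-back $H$ of the hyperplane at infinity has snc
support $\D$. Then $V\to U$ is proper and birational, so $U$ is covered by $\Gm$ if and
only if $V$ is. Since $H$ is big, so is $\D$. Therefore $K_X+\D$ is big if and only if
$K_X+(1-\epsilon)\D$ is pseudo-effective for some $\epsilon>0$. The dichotomy now
follows from Theorem \ref{thm:A}, and (a) follows by applying it to subvarieties.

For (b), suppose that $U$ is covered by $\Gm$. The countably many families of maps
$\Gm\to U$ are defined over $\overline\Q$. So some non-constant map, defined over a
number field, does not factor through the given closed subset. For large $S$ it is
given by Laurent polynomials with $S$-integral coefficients, and there are infinitely
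many $S$-units. Their images include infinitely many $S$-integral points outside the
closed subset.
\end{proof}

\section{The structure theorem}\label{S:structure}

A cylinder defines a multi-valued vector field $t\partial_t$ on $V$. We show that its
poles produce affine lines, and that in the absence of poles its branches generate a
torus action. The second step is modelled on the theorem of Hwang, Kebekus and
Peternell \cite{HKP}, that deformations of a surjective morphism onto a non-uniruled
variety come from automorphisms of a cover. The first is an algebraic form of Brody's
rescaling, close to Jelonek's results on non-proper polynomial maps \cite{Je}:

\begin{lem}\label{lem:rescale}
Let $U\subset\A^d$ be a closed subvariety. Let $\mathfrak o\supset\C$ be a discrete
valuation ring, with fraction field $L$ and residue field $k$. Let
$\gamma(s)=\sum_jc_js^j$, with $c_j\in L^d$, be a morphism from $\Gm$ to $U$ over $L$,
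such that $\gamma(1)\in\mathfrak o^d$. If some $c_j$ is not in $\mathfrak o^d$, then
there is a non-constant morphism $\A^1_k\to U_k$ sending $0$ to the reduction of
$\gamma(1)$.
\end{lem}

\begin{proof}
Let $v$ be the valuation, extended to vectors by taking the minimum, and let $\varpi$
be a uniformiser. Write $\gamma(1+y)=\sum_{i\ge0}b_iy^i$. The series $(1+y)^j$ are
linearly independent, so the $b_i$ and the $c_j$ span the same $\Q$-vector space.
Hence the $v(b_i)$ are bounded below, and one of them, with $i\ge1$, is negative. Put
$\lambda=\max_{i\ge1}(-v(b_i)/i)>0$. Adjoin a root of $\varpi$ so that
$\varpi^\lambda$ is defined; this does not change $k$. The series
$\gamma(1+\varpi^\lambda z)$ has integral coefficients, whose valuations tend to
infinity. Its reduction is a non-constant polynomial map, and it satisfies the
equations of $U$.
\end{proof}

From now on $V$ is as in Theorem \ref{thm:B}, and $\kappa=\bar\kappa(V)$. As in the
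proof of \ref{cor:lang}, choose the compactification so that $\D$ is the support of a
big and base point free effective divisor $H$. By \ref{lem:degree}(ii), $K_X+\D$ is
pseudo-effective.

\begin{lem}\label{lem:iitaka}
We have $\kappa\ge0$. If $\kappa<n$, there is a free curve $f$ with
$(K_X+\D)\cdot f=0$ and $h^0(f^*\Omega_X)\le\kappa$.
\end{lem}

\begin{proof}
Put $\Theta=\D-\epsilon H+\epsilon H'$, with $H'\in|H|$ general and $\epsilon>0$ small
and rational. Then $(X,\Theta)$ is klt and $\Theta\sim_\Q\D$ is big. By
\cite[Theorem 1.2]{BCHM} and the base point free theorem, this pair has a
$\Q$-factorial minimal model $(X',\Theta')$ with $K_{X'}+\Theta'$ semi-ample. So
$\kappa\ge0$, and the associated fibration $X'\to Z$ has $\dim Z=\kappa$.

Suppose $\kappa<n$, and let $Y$ be a general fibre. The pair $(Y,\Theta'|_Y)$ is klt,
and $\Theta'|_Y\sim_\Q-K_Y$ is big. For small rational $\delta>0$ the pair
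$(Y,(1+\delta)\Theta'|_Y)$ is klt, and its log canonical class $-\delta K_Y$ is big.
Its log canonical model exists by \cite{BCHM}. It is a birational contraction of $Y$
and a klt Fano variety. Take a very free curve in its smooth locus by \ref{thm:Xu},
and transport it to $Y$, $X'$ and $X$ by \ref{rmk:lift}.
\end{proof}

If $\kappa=n$ there is nothing more to prove, so suppose that $\kappa<n$. Fix $l\ge1$
and a non-zero $\omega\in H^0(X,l(K_X+\D))$. Let $X^\circ\supset V$ be the complement
of those components of $\D$ along which this section vanishes. For a cylinder $g$, the
bundle $g^*\cT$ is trivial along $\PP^1$. Hence
\begin{equation}\label{eq:invariant}
g^*\omega=\omega_Q\otimes(dt/t)^{\otimes l}
\end{equation}
for a pluricanonical form $\omega_Q$ on $Q$. The same holds for every log
pluricanonical form on $X$.

\begin{defn}
The \emph{spectral variety} $S_g$ of a cylinder $g$ is the closure, in the total space
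of $\cT$, of the image of the map $dg(t\partial_t)$ from $Q\times\PP^1$. It has
dimension $n$ and dominates $X$.
\end{defn}

\begin{lem}\label{lem:finite}
Let $g:Q\times\PP^1\to X$ be a cylinder. Then
\begin{enumerate}
\item[(i)] the integral closure $R$ of $\cO(V)$ in $\C(Q)(t)$ is a graded subring of
$\C(Q)[t,t^{-1}]$;
\item[(ii)] $S_g\to X$ is finite over $X^\circ$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The ring $\C(Q)[t,t^{-1}]$ is normal and contains $\cO(V)$, so it contains $R$.
Write $h\in R$ as $\sum_jh_j$ with $h_j\in\C(Q)t^j$. Then $h\mapsto\sum_jh_js^j$
defines a morphism $\gamma$ from $\Gm$ to $\Spec R$ over the fraction field of $R$,
and $\gamma(1)$ is the generic point. Suppose that some $h_j$ has a pole along a prime
divisor $\Gamma$ of $\Spec R$. Then \ref{lem:rescale} gives an affine line, defined
over $\C(\Gamma)$, through the generic point of $\Gamma$. Spread it out and compose
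with the finite map $\Spec R\to V$. We obtain a subvariety of $V$ of codimension at
most one which is covered by $\A^1$, contrary to hypothesis. As $R$ is normal, every
$h_j$ lies in $R$.

(ii) We must show that the coordinates of $t\partial_t$ in a local frame of $\cT$ are
integral over $\cO_{X^\circ}$. It suffices to show that they are regular at every
valuation $v$ of $\C(Q)(t)$ lying over a prime divisor of $X^\circ$. For divisors
meeting $V$ this follows from (i), which gives $t\partial_t(\cO(V))\subset R$.

So let $v$ lie over a component $\D_i$ along which $\omega$ does not vanish. Choose a
smooth projective model $\overline Q$ of $Q$ on which the divisor of $\omega_Q$ has
snc support $\Sigma$, and put
\[
Y=\overline Q\times\PP^1,\qquad
\partial Y=(\Sigma\times\PP^1)\cup(\overline Q\times\{0,\infty\}).
\]
Choose a smooth projective model $Y'$ of $Y$, with morphisms $a:Y'\to Y$ and
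$b:Y'\to X$, on which $v$ is given by a divisor $\Gamma$, and such that the preimages
of $\partial Y$ and $\D$ lie in an snc divisor $\partial Y'$. Consider
\[
a^*T_Y(-\log\partial Y)\xleftarrow{\ da\ }T_{Y'}(-\log\partial Y')
\xrightarrow{\ db\ }b^*\cT .
\]
Since $\Gamma$ dominates $\D_i$, the map $db$ is an isomorphism at the generic point of
$\Gamma$. So $b^*\omega$ is a regular section of $l(K_{Y'}+\partial Y')$ which does not
vanish along $\Gamma$. In particular $g^*\omega$ has poles of order at most $l$ on $Y$,
and is therefore a regular section of $l(K_Y+\partial Y)$. Its pull-back $b^*\omega$ is
then divisible by $(\det da)^l$, so $da$ is also an isomorphism at the generic point of
$\Gamma$. Since $t\partial_t$ is a section of $T_Y(-\log\partial Y)$, the vector
$db\,(da)^{-1}(t\partial_t)$ is regular at $v$.
\end{proof}

\begin{lem}\label{lem:constant}
Let $k\supset\C$ be an algebraically closed field. Let $f:\PP^1_k\to X$ be a morphism
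such that $f^*\cT$ is trivial and $\omega$ does not vanish identically on the image.
Then for every cylinder $g$, the preimage of $S_g$ in the total space of $f^*\cT$ is,
as a set, a finite union of graphs of global sections.
\end{lem}

\begin{proof}
As $f^*(K_X+\D)$ has degree zero, $f$ misses the zeros of $\omega$, and so maps to
$X^\circ$. By \ref{lem:finite}(ii), the preimage
$S_g\times_X\PP^1_k\subset\A^n_k\times\PP^1_k$ is finite over $\PP^1_k$. Since $X$ is
smooth, it is locally cut out by $n$ equations in the $(n+1)$-dimensional $k$-variety
$S_g\times\PP^1_k$, so it has no isolated points. Its components are thus complete
curves, and each projects to a point of $\A^n_k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
By \ref{lem:iitaka} and \ref{lem:fuchs}, there is a Fuchsian family $F$ with
$F^*\D=M\times\{p_1,\dots,p_r\}$ and $h^0(f_m^*\Omega_X)\le\kappa$. Let $g_j$ be the
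cylinder which \ref{prop:collide} associates to $p_j$.

Put $\KK=\C(V)$. Let $\Xi$ be the finite set of points of $\bigcup_jS_{g_j}$ over the
geometric generic point $\Spec\overline\KK\to X$. Its elements are derivations
$\KK\to\overline\KK$, and we extend them uniquely to $\overline\KK$. Their values on
$\KK$ generate a finite Galois extension $\LL/\KK$. Every $\xi\in\Xi$ preserves $\LL$,
and the Galois group $G$ acts faithfully on $\Xi$ by conjugation. Let $\widetilde V$ be
the normalisation of $V$ in $\LL$.

\begin{claim}\label{claim:torus}
The elements of $\Xi$ commute, and each generates an action of $\Gm$ on
$\widetilde V$.
\end{claim}

Let $\xi\in\Xi$. For one of our cylinders $g:Q\times\PP^1\to X$, and a suitable
$\KK$-embedding $\C(Q)(t)\subset\overline\KK$, we have $\xi=t\partial_t$. Let $k$ be
the algebraic closure of $\C(Q)$ in $\overline\KK$. Apply \ref{lem:constant} to the
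geometric generic member $\PP^1_k\to X$ of $g$, and to each $S_{g_j}$. It shows that
every $\xi'\in\Xi$ is a $k$-linear combination of $t\partial_t$ and of vector fields on
$Q$. Hence $[\xi,\xi']=0$, and $\LL\subset k(t)$.

Replacing $Q$ by a variety \'etale over it, we may therefore suppose that
$\LL\subset\C(Q)(t)$. In the notation of \ref{lem:finite}(i),
$\cO(\widetilde V)=R\cap\LL$ is then a $\xi$-stable subring of the graded ring $R$. So
it is the sum of the eigenspaces of $\xi$, whose eigenvalues are integers. This proves
the claim.

We thus have an action of $\Gm^{\Xi}$ on $\widetilde V$. Let $\TT$ be the quotient
torus which acts faithfully. It is normalised by $G$, and $G$ acts faithfully on it.
Its general orbit has dimension $\dim\TT$, as for any faithful torus action. By
\eqref{eq:invariant}, the pull-back to $\widetilde V$ of every log pluricanonical form
on $X$ is $\TT$-invariant.

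\begin{claim}
$\dim\TT=n-\kappa$.
\end{claim}

The ratios of log pluricanonical forms of equal weight are $\TT$-invariant, and they
generate a field of transcendence degree $\kappa$. So $\dim\TT\le n-\kappa$.

For the other inequality, let $f$ be a general member of $F$. Let
$\varrho_j\in H^0(f^*\cT)$ be the section whose value at $p_j$ is the Euler vector,
and let $\D_i$ be the component of $\D$ through $f(p_j)$. Near $Q\times\{0\}$ the
logarithmic differential of $g_j$ is an isomorphism and
$g_j^*\D=g_j^*\D_i=Q\times\{0\}$. Hence $Q\times\{0\}$ dominates $\D_i$, and along it
$dg_j(t\partial_t)$ is the Euler vector. Being closed, $S_{g_j}$ contains the Euler
vector at $f(p_j)$. By \ref{lem:constant} it contains $\varrho_j(s)$ for every
$s\in\PP^1$.

For general $s$, the point $f(s)$ is a general point of $V$. If $y\in\widetilde V$ lies
over it, the fibre of $\bigcup_jS_{g_j}$ over $f(s)$ consists of the values at $y$ of
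the elements of $\Xi$. So all the $\varrho_j(s)$ are tangent to the orbit $\TT y$. On
the other hand, a section of the trivial bundle $f^*\Omega_X(\log\D)$ which annihilates
every $\varrho_j$ has no residues, and so is a section of $f^*\Omega_X$. The
$\varrho_j$ therefore span a space of dimension at least
$n-h^0(f^*\Omega_X)\ge n-\kappa$. This proves the claim.

\begin{claim}\label{claim:divisor}
No non-trivial subtorus of $\TT$ fixes a divisor of $\widetilde V$ pointwise.
\end{claim}

Suppose that $\Gm\subset\TT$ does. Its weights on the cotangent space at a general
point of the divisor are $0,\dots,0,a$. Considering leading terms at this point, we see
that every weight on $\cO(\widetilde V)$ is a non-negative multiple of $a$. After
inverting the parameter if necessary, the action extends to
$\A^1\times\widetilde V\to\widetilde V$. Then $V$ is covered by $\A^1$, contrary to
hypothesis. This proves the claim.

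We can now show that $\widetilde V\to V$ is \'etale. By purity of the branch locus, it
suffices to exclude ramification along a prime divisor $\Gamma\subset\widetilde V$.
Such a $\Gamma$ is fixed pointwise by some $\sigma\ne1$ in $G$. It is also a component
of the zero divisor of the pull-back of $\omega$, which is $\TT$-invariant, so $\Gamma$
is $\TT$-stable. The image of the homomorphism
\[
\TT\longrightarrow\TT,\qquad u\longmapsto\sigma u\sigma^{-1}u^{-1}
\]
therefore fixes $\Gamma$ pointwise. This image is a non-trivial subtorus, because $G$
acts faithfully on $\TT$. That contradicts \ref{claim:divisor}.

If $\kappa=0$, then $\widetilde V$ is a smooth affine toric variety with torus $\TT$.
The complement of its open orbit is a union of divisors, each fixed pointwise by a
one-dimensional subtorus. By \ref{claim:divisor} the complement is empty, so
$\widetilde V\cong\Gm^n$.

Finally, suppose that some stabiliser is infinite. Then a subtorus $\Gm\subset\TT$
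fixes a point $y$ of the smooth variety $\widetilde V$, and it has a non-zero weight on
$T_y\widetilde V$. By the Bia\l ynicki-Birula decomposition, some non-trivial orbit has
$y$ as a limit. This orbit extends to an affine line in $\widetilde V$, and so gives one
in $V$.
\end{proof}

\begin{ex}\label{ex:affine}
Theorem \ref{thm:B} fails for quasi-affine varieties. Let $V$ be the complement in
$\A^2$ of the origin and of the conic $xy=1$. It contains the torus with coordinates
$x$ and $xy-1$, whose invariant form $dx\wedge dy/(xy-1)$ is regular on $V$. So
$\bar\kappa(V)=0$. On an affine line in $V$ the unit $xy-1$ would be constant, and this
is impossible, since the fibres of $xy$ on $V$ are disjoint unions of copies of $\Gm$.
Nevertheless $V$ is not a finite quotient of a torus, because it is not affine.
\end{ex}

\end{document}
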